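\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\spin}{\operatorname{spin}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\hd}[1]{\par\medskip\noindent{\bf #1}. }
\newenvironment{stm}[1]{\par\medskip\noindent{\bf #1.}\ \itshape}{\par\medskip}

\title{STAR-PRODUCTS AND THE DEGREES\\ OF INVARIANTS OF BINARY FORMS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $V_d$ be the space of complex binary forms of order $d$, with the
natural action of $SL_2$. Two numbers measure the complexity of the
invariants of $V_d$ or, more generally, of a finite-dimensional module $W$
over a reductive group.

\hd{Definition 1} For $F\in W$, let $\sigma(F)$ be the least positive degree
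of a homogeneous invariant that does not vanish at $F$. If there is none,
$F$ is called {\it null}. Put $\sigma(W)=\max\sigma(F)$, over all non-null
$F$. Thus $\sigma(W)$ is the least degree up to which the invariants define
the nullcone.

\hd{Definition 2} Let $\beta(W)$ be the least degree up to which the
invariants generate the whole algebra of invariants.

\medskip

Estimating these numbers for binary forms is a classical problem. Jordan
\cite{Jor} proved that $\beta(V_d)\le d^6$ (see \cite{KW} for a modern
account). Hilbert \cite{Hil} showed that the invariants defining the
nullcone control all the others. His approach was made effective by Popov
\cite{Pop}, and then by Derksen \cite{Der}, who obtained
$\sigma(V_d)\le 2d^3$. These are the best general bounds known to us.

In 1985 Dixmier \cite{Dix} predicted much smaller values. He conjectured
that for odd $d\ge15$ there is a homogeneous system of parameters of degrees
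$4,6,\dots,2d-2$, and he made similar conjectures, with top degree $d-1$,
for even $d$. His conjecture implies that
$$
\sigma(V_d)=2d-2\qquad\hbox{for odd } d\ge15 .
$$
See \cite{BDP} and \cite{Abd} for partial results on these conjectures.

We prove this formula, in exactly the predicted range. We also show that
$d-1\le\sigma(V_d)\le 2d-2$ for even $d\geq 4$, which settles the order of
growth of $\sigma(V_d)$. As a consequence, Jordan's bound $d^6$ is replaced
by $2d^2$. We do not prove the existence of Dixmier's systems of parameters.

\medskip

We use the language of Ovsienko \cite{Ovs} (see also \cite{OS}):
the transvectants are viewed together, as the terms of an associative
$sl_2$-equivariant product. In \cite{Ovs} associativity forces the first
non-zero term of a $\star$-commutator to be a cocycle. Here we look at the
first non-zero term of the Moyal square $F\star F$, counted from the
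constant term. The action of $U(sl_2)$ on $V_d$ forces this term either to have small order or
to have small rank as a binary form. In both cases it leads to an invariant
of small degree.

The use of quadratic covariants to detect null forms goes back to Hilbert
\cite{Hil}. The closest earlier result is that of Weyman \cite{Wey}: if all
the quadratic covariants of $F$ of order at most $d$ vanish, then $F$ is
null. Our Proposition 1 gives information about $F$ when far fewer of them
vanish.

\section{Transvectants as an associative product}

\hd{2.1 Weights}
The {\it spin} of a form of order $r$ is $r/2$. The {\it weight} of a
non-zero form $G$ at a point $z\in\PP^1$ is
$$
\wt_zG=(\hbox{multiplicity of the root } z)-\spin G .
$$
By Hilbert's criterion, $G$ is null if and only if $\wt_zG>0$ for some $z$.
We call $G$ {\it extremal} at $z$ if $|\wt_zG|=\spin G$.

When $z$ is fixed, we use coordinates $x,y$ in which $z$ is the root of $x$,
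and we put
$$
e=x\partial_y,\qquad h=\tfrac12(x\partial_x-y\partial_y),\qquad
f=y\partial_x .
$$
The monomial $x^ay^b$ has $h$-weight $(a-b)/2$. Write $G=\sum G_\alpha$ for
the decomposition into weight components. Then $\wt_zG$ is the least
$\alpha$ with $G_\alpha\ne0$.

\hd{2.2 The Moyal square}
The Moyal product is $F\star G=\sum_i\frac1{2^ii!}\{F,G\}_i$, where
\begin{equation}\label{tra}
\{F,G\}_i=\sum_{l=0}^i(-1)^l\binom il\,
\partial_x^{i-l}\partial_y^lF\cdot\partial_x^l\partial_y^{i-l}G .
\end{equation}
On binary forms, $\{F,G\}_i$ is the $i$-th transvectant. In particular,
$\langle F,G\rangle=\{F,G\}_d$ is a non-degenerate invariant bilinear form
on $V_d$. It pairs the weight $\alpha$ with the weight $-\alpha$.

By a {\it covariant of $F$ of degree $m$} we mean the value at $F$ of a
homogeneous covariant of degree $m$. Degrees add under transvectants. If $X$
is a non-null covariant of $F$ of degree $m$, then
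$\sigma(F)\le m\,\sigma(X)$.

For $F\in V_d$, the terms of $F\star F$ are, up to constants, the quadratic
covariants
$$
C_j=\{F,F\}_{d-j}\in V_{2j},\qquad 0\le j\le d .
$$
They vanish unless $j\equiv d \pmod 2$. For $F\ne0$, the {\it first term} of
$F\star F$ is the non-zero $C_j$ of least spin $j$.

\hd{2.3 Operator form of the product}
Quadratic forms act on $V_d$ by $\star$-commutators, and these operators
span $\langle e,h,f\rangle$. Let $\U_t\subset\End V_d$ be the span of the
products of at most $t$ of them. The Casimir element acts by a scalar, so
the associated graded algebra is a quotient of $\bigoplus_tV_{2t}$.
Comparison with the Clebsch--Gordan formula gives
$$
\U_t=\U^0\oplus\dots\oplus\U^t,\qquad \U^j\cong V_{2j},\qquad
0\le j\le t\le d .
$$
The space $\U^j$ consists of the transvectant operators $G\mapsto\{u,G\}_j$
with $u\in V_{2j}$.

These operators compose as in a $\star$-product. An element $a\in\U_t$ has a
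{\it symbol} $\bar a\in\U_t/\U_{t-1}=V_{2t}$, and
$\overline{ab}=\bar a\,\bar b$ as long as the total degree is at most $d$.
The symbols of $e,h,f$ are non-zero multiples of $x^2,xy,y^2$. The adjoint
$a^\tau$ of $a$ with respect to $\langle\ ,\ \rangle$ has symbol
$(-1)^t\bar a$.

Define $\Lambda(a)=\langle aF,F\rangle$. Up to a factor there is only one
equivariant map $V_d\otimes V_d\to V_{2j}$. Therefore
\begin{equation}\label{lam}
\Lambda(a)=c_j\langle\bar a,C_j\rangle\quad(a\in\U^j),
\qquad\qquad \langle aF,bF\rangle=\Lambda(b^\tau a),
\end{equation}
with constants $c_j\ne0$. In particular, on elements of $\U^j$ of weight
$l$, the functional $\Lambda$ detects the component of $C_j$ of weight $-l$.

\hd{2.4 Rank}
We recall Sylvester's theorem (see \cite[\S1.3]{IK}). Let $\lambda$ be a
non-zero linear functional on $V_r$. There is an integer $s$ with
$1\le s\le r/2+1$ such that, for every $a$, the pairing
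$(u,u')\mapsto\lambda(uu')$ on $V_a\times V_{r-a}$ has rank
$$
\min(a+1,\ s,\ r-a+1).
$$
If $s\le r/2$, then $s$ is the least order of a non-zero form $P$ with
$\lambda(PV_{r-s})=0$. We call $s$ the {\it rank} of $\lambda$. The rank of
$G\in V_r$ is the rank of $\langle\,\cdot\,,G\rangle$.

\section{Main theorems}

This section collects the results. Sections 4--7 contain the proofs.

\hd{3.1 The nullcone}

\begin{stm}{Theorem 1}
{\rm (a)} If $d\ge15$ is odd, then $\sigma(V_d)=2d-2$.

{\rm (b)} If $d\ge4$ is even, then $d-1\le\sigma(V_d)\le2d-2$.
\end{stm}

A linear bound also holds for systems of forms, however many forms they
contain.

\begin{stm}{Theorem 2}
Let $d\ge1$, and let $W$ be a finite direct sum of modules $V_r$ with
$r\le d$. Then $\sigma(F)\le4d$ for every non-null $F\in W$.
\end{stm}

\hd{3.2 Generators}

\begin{stm}{Theorem 3}
If $d\ge15$, or if $d\ge4$ is even, then
$$\beta(V_d)\le2(d-1)(d-2).$$
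For $W$ as in Theorem 2, one has
$\beta(W)\le\min\bigl(4d\dim W,\ \frac43d(d+2)^3\bigr)$.
\end{stm}

\hd{3.3 The first term}
All three theorems rest on the following inequality.

\begin{stm}{Proposition 1}
Let $0\ne F\in V_d$. Suppose that the first term of $F\star F$ has spin
$\rho$ and rank $s$. Then
$$
\sum_{t=0}^{\rho}\min(2t+1,\ s,\ 2\rho-2t+1)\le d+1 .
$$
\end{stm}

Summing the left-hand side gives the two consequences that we need:
\begin{align}
d&\ge2\rho-1 &&\hbox{if } s\ge2,\label{in1}\\
d&\ge(2j+1)\rho-2j^2 &&\hbox{if } s\ge2j+1 .\label{in2}
\end{align}

\section{The first term of the Moyal square}

\hd{4.1 Triangular pairings}

\begin{stm}{Lemma 4.1}
Let $0=W_{-1}\subset W_0\subset\dots\subset W_n$ be subspaces of a space
with a bilinear form. Suppose that $\langle W_t,W_{t'}\rangle=0$ whenever
$t+t'<n$. Let $r_t$ be the rank of the induced pairing between $W_t/W_{t-1}$
and $W_{n-t}/W_{n-t-1}$. Then the rank of the form on $W_n$ is at least
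$\sum_t r_t$.
\end{stm}

\noindent{\bf Proof}. In a basis adapted to the filtration, the Gram matrix
is block triangular with respect to the antidiagonal. Its antidiagonal
blocks have ranks $r_t$. $\square$

\hd{4.2 Proof of Proposition 1}
Put $W_t=\U_tF$ for $0\le t\le\rho$, and let $a\in\U_t$, $b\in\U_{t'}$. By
(\ref{lam}), $\langle aF,bF\rangle=0$ if $t+t'<\rho$. If $t+t'=\rho$, then
$$
\langle aF,bF\rangle=(-1)^{t'}c_\rho\langle\bar a\,\bar b,C_\rho\rangle .
$$
So $r_t$ is the rank of the pairing on $V_{2t}\times V_{2\rho-2t}$ defined
by $C_\rho$. It remains to apply Sylvester's theorem and Lemma 4.1.
$\square$

\hd{4.3 Forms of small rank}

\begin{stm}{Lemma 4.2}
Let $G$ be a non-null form of order $2\rho\ge2$ and rank $s$. Then $s\ge2$.
If $s=\rho+1$, then $\sigma(G)\le\rho+1$. If $s\le\rho$, then the first term
of $G\star G$ has spin at most $s-1$.
\end{stm}

\noindent{\bf Proof}. Put $r=2\rho$ and
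$\lambda=\langle\,\cdot\,,G\rangle$. If $s=\rho+1$, the determinant of the
pairing on $V_\rho\times V_\rho$ is a non-vanishing invariant of degree
$\rho+1$.

Let $s\le\rho$, and let $Z\subset\PP^1$ be the divisor of the form $P$ of
2.4. Then $\lambda$ factors through restriction to $Z$. It is a sum of
functionals $\lambda_z$ on the local components of $Z$, and each
$\lambda_z$ is non-zero because $s$ is minimal. If $P=x^s$, then $x^{r-s+1}$
divides $G$, so $G$ is null. Hence $Z$ contains two distinct points
$z_1,z_2$, and $s\ge2$.

Regard $V_r\otimes V_r$ as the space of forms of bidegree $(r,r)$, and put
$\Delta=x_1y_2-x_2y_1$. The submodule
$\Delta^{r-s+1}(V_{s-1}\otimes V_{s-1})$ is the sum of the irreducible
components of spin at most $s-1$. Suppose that all the terms of $G\star G$
of spin at most $s-1$ vanish. Then $\lambda\otimes\lambda$ kills this
submodule. But $V_{s-1}$ maps onto the space of sections over $Z$, and
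$\Delta$ is invertible at $(z_1,z_2)$. Hence
$\lambda_{z_1}\otimes\lambda_{z_2}=0$, a contradiction. $\square$

\section{Invariants from opposite weights}

In this section a point $z$ is fixed, and weights and extremality refer to
$z$.

\hd{5.1 Extremal transvectants}

\begin{stm}{Lemma 5.1}
Let $X,Y$ be forms of weights $\alpha,\beta$ such that
$$|\alpha+\beta|\ge|\spin X-\spin Y| .$$
Then their transvectant of spin $|\alpha+\beta|$ is non-zero, extremal, and
of weight $\alpha+\beta$.
\end{stm}

\noindent{\bf Proof}. Transvectants respect the weight grading. So it is
enough to show that this transvectant does not vanish on the lowest
monomials $x^ay^b$ of $X$ and $x^{a'}y^{b'}$ of $Y$.

Let $\alpha+\beta\le0$. Then the index in (\ref{tra}) is $i=a+a'$, and only
the term $l=a'$ can survive. It does survive if $a'\le b$ and $a\le b'$,
and this is the hypothesis. If $\alpha+\beta>0$, exchange the roles of $x$
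and $y$. $\square$

\medskip

The lemma always applies to $Y=X$. Thus a form of weight $\alpha$ has a
non-zero extremal quadratic covariant of weight $2\alpha$. If $\alpha=0$,
this is a non-zero invariant.

\hd{5.2 Pairing}
Call a positive integer $a$ {\it admissible} for $X$ if $a$ is even, or if
$$(2a-1)\,|\wt_zX|\ge\spin X .$$
For an extremal $X$, every $a$ is admissible.

\begin{stm}{Lemma 5.2}
Let $F$ be a point of an $SL_2$-module. Let $X,Y$ be covariants of $F$ of
degrees $m,m'$ and of weights $u>0$ and $-w<0$. Let $a$ be admissible for
$X$ and $b$ admissible for $Y$, with $au=bw$. Then $\sigma(F)\le am+bm'$.
\end{stm}

\noindent{\bf Proof}. We claim that $X$ has an extremal covariant of degree
$a$ and weight $au$. For even $a$, take a power of the extremal quadratic
covariant. If $a=1$, then $X$ itself is extremal. For odd $a\ge3$, apply
Lemma 5.1 to $X$ and the extremal covariant of weight $(a-1)u$. The required
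inequality $au\ge|(a-1)u-\spin X|$ follows from admissibility.

In the same way, $Y$ has an extremal covariant of degree $b$ and weight
$-bw$. These two forms have equal spins and opposite weights. By Lemma 5.1
their pairing is a non-zero invariant. $\square$

\section{Proof of Theorem 1}

\hd{6.1 The lower bound and the induction}
The form $x^d+xy^{d-1}$ has simple roots, so it is not null. Its monomials
have weights $d/2$ and $-(d-2)/2$. An invariant that does not vanish on it
must contain a monomial of weight zero in the two corresponding
coefficients. The degree of such a monomial is a multiple of
$(2d-2)/\gcd(d,d-2)$. This gives the lower bounds in (a) and (b).

We prove $\sigma(V_d)\le2d-2$ by induction, for all even $d\geq 2$ and all
odd $d\ge15$. For $d=2,4,6,8$, the classical systems of parameters give
\begin{equation}\label{base}
\sigma(V_2)=2,\qquad\sigma(V_4)=3,\qquad\sigma(V_6)\le10,\qquad
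\sigma(V_8)=7
\end{equation}
(see \cite{GY} and, for the octavic, \cite{Shi}).

So let $d\ge10$ be even or $d\ge15$ be odd, and assume the bound for all
smaller even orders. Let $F\in V_d$ be non-null, and let $C=C_\rho$ be the
first term of $F\star F$. If $\rho=0$, then $\sigma(F)\le2$. From now on
$\rho\ge1$.

\hd{6.2 The first term is not null}
If $4\rho\le d+1$, the induction hypothesis gives
$\sigma(F)\le2(4\rho-2)\le2d-2$. Assume that $4\rho\ge d+2$. Since
$\rho\equiv d\pmod 2$, we have $\rho\ge4$. If $\rho=4$, then
$\sigma(F)\le14$ by (\ref{base}). So we may assume that $\rho\ge5$.

Let $s$ be the rank of $C$. If $s=\rho+1$, then $d\ge3\rho-2$ by
(\ref{in2}), and Lemma 4.2 gives $\sigma(F)\le2\rho+2\le2d-2$.

Let $s\le\rho$, and let $X$ be the first term of $C\star C$. Its spin is an
even number $2j$, and $2j+1\le s\le\rho$ by Lemma 4.2. If $j=0$, then
$\sigma(F)\le4$. Otherwise (\ref{in2}) and $d\le4\rho-2$ give
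$(2j-3)\rho\le2j^2-2$. Since $\rho\ge2j+1$, only two cases remain:
\begin{equation}\label{two}
j=1,\ \ d\ge3\rho-2;\qquad\hbox{or}\qquad
j=2,\ \ \rho\in\{5,6\},\ \ d\ge5\rho-8\ge17 .
\end{equation}
If $X$ is not null, then (\ref{base}) gives $\sigma(F)\le12$ in the first
case and $\sigma(F)\le28$ in the second. Both bounds are at most $2d-2$.

Let $X$ be null, with $\wt_zX=u\ge1$, and put $\wt_zC=-v\le0$. The numbers
$u\le2j$ and $v\le\rho$ are integers. By 5.1, $C$ has a non-zero quadratic
covariant of spin $2v$, so $v\ge j$. We now apply Lemma 5.2 to covariants of
$C$, namely to $X$ and to $C$ itself.

\begin{itemize}
\item Let $u\ge2$. Then $a=v$ is admissible for $X$, because
$(2v-1)u\ge2j$. Also $b=u$ is admissible for $C$: either $u$ is even, or
$u=3$, $j=2$ and $5v\ge10>\rho$. Hence $\sigma(C)\le2v+u$.

\item Let $u=1$ and $v\le\lceil\rho/2\rceil$. Take $(a,b)=(2v,2)$. Then
$\sigma(C)\le4v+2$.

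\item Let $u=1$ and $v\ge\lceil\rho/2\rceil+1$. Put $i=\rho-v$ if $j=1$, and
$i=1$ if $j=2$. In both cases $v-i\ge|\rho-2ji|$ and $v-i\ge j+1$. Lemma
5.1, applied to $X^i$ and $C$, gives an extremal covariant $Y$ of $C$ of
degree $2i+1$ and weight $-(v-i)$. The number $a=v-i$ is admissible for $X$.
Lemma 5.2 for $X,Y$ with $b=1$ gives $\sigma(C)\le2v+1$.
\end{itemize}

In all three cases
$\sigma(C)\le\max(2\rho+2j,\ 4\lceil\rho/2\rceil+2)$. By (\ref{two}), this
is at most $d-1$ unless $(j,\rho,d)=(1,5,13)$, and $d=13$ is excluded. Hence
$\sigma(F)\le2d-2$.

\hd{6.3 The first term is null: the Borel subalgebra}
Let $\wt_zC>0$, and put $\wt_zF=-v\le0$. By 5.1, $C_{2v}$ has weight $-2v$.
Let $n\le2v$ be the least spin for which $C_n\ne0$ and $\wt_zC_n\le0$. Put
$$Y=C_n,\qquad\wt_zY=-w .$$
If $w=0$, then $\sigma(F)\le4$ by 5.1. So assume that $w\ge1$.

Let $u\geq 1$ be the least weight of a non-zero $C_j$ with $j<n$. Let $X$ be
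such a $C_j$ of weight $u$, chosen with the largest possible spin. Then
$$u\le\spin X\le n-2 .$$

We now repeat the proof of Proposition 1 using only $e$ and $h$. Let
$\B_t\subset\U_t$ be the span of the $e^lh^i$ with $l+i\le t$. For $t\le d$,
the quotient $\B_t/\B_{t-1}$ is the space of homogeneous polynomials of
degree $t$ in two commuting variables $e,h$.

By (\ref{lam}), $\Lambda$ vanishes on all elements of $\U_{n-1}$ of
non-negative weight. So it induces a functional $\varphi$ on
$\B_n/\B_{n-1}$, and $\varphi(e^lh^{n-l})$ is a non-zero multiple of the
coefficient of weight $-l$ in $Y$. Thus
\begin{equation}\label{phi}
\varphi(e^wh^{n-w})\ne0,\qquad\varphi(e^lh^{n-l})=0\quad\hbox{for } l>w .
\end{equation}

Put $W_t=\B_tF$. These spaces satisfy the hypothesis of Lemma 4.1, and the
antidiagonal pairings are given by $\pm\varphi(ab)$. All the $W_t$ lie in
the span $V^{\ge-v}$ of the monomials of weight at least $-v$. The form
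$\langle\ ,\ \rangle$ has rank $2v+1$ on this span. Hence there are two
possibilities.

\begin{itemize}
\item If $\varphi$ has rank at least $2$, then $r_0=r_n=1$ and $r_t\ge2$ for
$0<t<n$. So $2n\le2v+1$.

\item If $\varphi$ has rank $1$, it is a multiple of evaluation at a point
$(e:h)$. Since $w\ge1$, (\ref{phi}) shows that this point has the form
$(1:c)$ and that $w=n$. A substitution $y\mapsto y+c'x$ adds an arbitrary
multiple of $e$ to $h$ and does not change $\wt_z$. So we may assume that
$c=0$.
\end{itemize}

\hd{6.4 The case $2n\le2v+1$}
Here $n\le(d+1)/2$ and $u+w\le2n-2\le d-1$. We apply Lemma 5.2 to $X$ and
$Y$.

If $u+w\le(d-1)/2$, take $(a,b)=(2w,2u)$. This gives
$\sigma(F)\le4(u+w)\le2d-2$. If $uw\ge n$, then $(a,b)=(w,u)$ is admissible,
and $\sigma(F)\le2(u+w)\le2d-2$.

It remains to treat $u+w\ge d/2$ and $uw<n$. If $u,w\ge2$, then
$uw\ge2(u+w-2)\ge d-4\ge n$, which is excluded. If $w=1$, then
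$u+w\le n-1<d/2$, which is also excluded. Hence
$$u=1,\qquad w=n-1,\qquad n\ge d/2 .$$

Suppose that $\spin X\ge2$. Lemma 5.1 applies to $X$ and $Y$, and gives an
extremal covariant of $F$ of degree $4$ and weight $-(n-2)$. Pair it with
$X$, taking $(a,b)=(n-2,1)$. This gives $\sigma(F)\le2n\le d+1$.

Finally, we show that $\spin X=1$ is impossible. In that case $d$ is odd,
and $2n=d+1\ge16$. By (\ref{phi}), $\varphi$ has rank at least $2$, so
$$d+1\ge\dim W_n\ge\dim W_2+2(n-3)+1 .$$
Thus $\dim W_2\le5$, while $\dim\B_2=6$. So $DF=0$ for some non-zero
$D\in\B_2$. Let $D_0$ be the non-zero component of $D$ of lowest weight. Let
$*$ be the adjoint for the Hermitian product on $V_d$ with $e^*=f$ and
$h^*=h$. Then
$$0=\Lambda(fD_0^*D)=\Lambda(fD_0^*D_0),$$
because the other terms lie in $\U_5$ and have non-negative weight.

By the choice of $X$, the only $C_j$ with $j\le5$ that has a component of
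weight $1$ is $C_1$. So on elements $b\in\U_5$ of weight $-1$, the value
$\Lambda(b)$ depends only on the component of $b$ in $\U^1$, and equals a
fixed non-zero multiple of $\tr(eb)$. Consequently
$$0=\tr(efD_0^*D_0)=\tr\bigl((D_0e)(D_0e)^*\bigr),$$
and $D_0e=0$. This is absurd, since $D_0e$ has a non-zero symbol.

\hd{6.5 The case $2n>2v+1$}
Now $\varphi$ is a multiple of evaluation at $(e:h)=(1:0)$, and $Y$ is
extremal. Lemma 5.2 with $(a,b)=(n,u)$ gives $\sigma(F)\le2(n+u)$. We have
to prove that $n+u\le d-1$.

Let $\overline V$ be the quotient of $V^{\ge-v}$ by the monomials of weight
greater than $v$. It has dimension $2v+1$, and it inherits the bilinear form
and the operators $e,h$. Let $\overline F$ and $\overline W_t$ be the images
of $F$ and $W_t$.

Each $\overline W_t/\overline W_{t-1}$ with $0\le t\le n$ is non-zero,
because $r_t=1$. Since $2n>\dim\overline V$, one of these quotients, with
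$0<t<n$, has dimension one. For this $t$, consider the map
$\B_t/\B_{t-1}\to\overline W_t/\overline W_{t-1}$. Its kernel has
codimension one and lies in the kernel of the pairing $\varphi(ab)$. So it
consists exactly of the multiples of $h$. This means that
$\overline W_{t-1}$ is stable under $h$.

If $\overline W_i$ is stable under $h$, then so is
$\overline W_{i+1}=\overline W_i+e\overline W_i$. Therefore
$\overline W_{n-1}$ is spanned by weight vectors.

Let $\alpha\le v$ be a weight with $F_\alpha\ne0$. Then $\overline W_{n-1}$
contains the images of $e^iF_\alpha$ for $0\le i\le n-1$. But
$\overline W_{n-1}$ is orthogonal to $\overline F$, and $F_{-v}\ne0$. So
$\alpha+i$ never equals $v$. Hence
$$\alpha\le v-n<0 .$$
Thus $F$ has no components with weights in $[0,v]$. Since $F$ is not null,
it has a component of positive weight. Let $\gamma>v$ be the least such
weight, and put $\delta=\gamma-v$.

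The only two weights of $F$ with sum $\delta$ are $\gamma$ and $-v$.
Therefore
$$
\Lambda\bigl(f^\delta(h+v)\bigr)
=(\gamma+v)\,\langle f^\delta F_\gamma,F_{-v}\rangle\ne0 .
$$
By (\ref{lam}), some $C_j$ with $j\le\delta+1$ has a non-zero component of
weight $\delta$. If $j<n$, then $u\le\delta$ by the definition of $u$. If
$j\ge n$, then $u\le n-2<\delta$. In both cases
$$n+u\le2v+\delta=\gamma+v\le2\gamma-1\le d-1 .$$
This completes the induction and the proof of Theorem 1.

\section{Systems of forms and generators}

\hd{7.1 Proof of Theorem 2}
First let $F$ be a single non-null form of order $r\geq 2$, and let $C_\rho$
be the first term of $F\star F$. We show that $\sigma(F)\le4r$. We may
assume that $\rho\ge1$.

If $C_\rho$ is not null, then $2\rho\le r+1$ by Lemma 4.2 and (\ref{in1}).
The bound for even orders gives $\sigma(F)\le2(4\rho-2)\le4r$.

If $\wt_zC_\rho=u>0$, put $\wt_zF=-v$. Then $u\le\rho\le2v\le r$, and
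$C_{2v}$ is extremal of weight $-2v$. Lemma 5.2 for $C_\rho$ and $C_{2v}$,
with $(a,b)=(2v,u)$, gives $\sigma(F)\le4v+2u\le4r$.

Now let $F=(F_1,\dots,F_N)\in W$ be non-null. If some $F_i$ is non-null, we
are done. Otherwise each non-zero $F_i$ has positive weight at exactly one
point. These points cannot all coincide, since then a one-parameter subgroup
would contract $F$ to zero. So at some point $z$ we have $\wt_zF_i=u>0$ and
$\wt_zF_k=-w<0$. Lemma 5.2 with the even numbers $(a,b)=(4w,4u)$ gives
$\sigma(F)\le4(u+w)\le4d$. $\square$

\hd{7.2 From the nullcone to the generators}
Derksen's general inequality \cite{Der} is quadratic in $\sigma$, and we
need a linear one. The proof below is the Frobenius argument of Hochster and
Huneke \cite{HH}, in the graded form used by Smith \cite{Smi}.

\begin{stm}{Lemma 7.1}
Let $W$ be a module over a complex reductive group, and let its algebra of
invariants $R$ have Krull dimension $\ell\ge1$. Then
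$\beta(W)\le\ell\,\sigma(W)$.
\end{stm}

\noindent{\bf Proof}. Put $S=\C[W]$ and $\sigma=\sigma(W)$. Choose
homogeneous invariants $g_1,\dots,g_k$, of positive degrees $d_i\le\sigma$,
that define the nullcone. By Hilbert's theorem, $R$ is finite over
$\C[g_1,\dots,g_k]$.

Adjoin variables $T_i$ of degree one with the relations $T_i^{d_i}=g_i$.
This gives graded algebras $R'\subset S'$, which are free of finite rank
over $R$ and $S$ respectively. The algebra $R'$ is finite over
$\C[T_1^\sigma,\dots,T_k^\sigma]$. By Noether normalization, it is finite
over $\C[y_1,\dots,y_\ell]$ for suitable linear combinations $y_j$ of the
$T_i^\sigma$. Each $y_j$ lies in the ideal $(g_1,\dots,g_k)S'$.

Let $I$ be a homogeneous invariant of degree $m>\ell\sigma$. It satisfies a
homogeneous monic equation, of degree $N$ say, over $\C[y]$. Hence, for
every $p\geq N$,
$$I^p=\sum_{i<N}P_{p,i}(y)\,I^i ,$$
where each non-zero $P_{p,i}$ is homogeneous of degree $(p-i)m/\sigma$ in
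the $y_j$. For large $p$ this degree exceeds $\ell(p-1)$, so
$I^p\in(y_1^p,\dots,y_\ell^p)$.

Suppose that $I\notin(g_1,\dots,g_k)S$. Choose a linear functional on $S_m$
that kills this ideal and takes the value $1$ at $I$. The functional, the
polynomials $I$ and $g_i$, the elements $y_j$ and the monic equation are all
defined over a finitely generated subring of $\C$. Reduce them modulo a
maximal ideal with finite residue field of large characteristic $p$.

After reduction, $y_j^p\in(g_1^p,\dots,g_k^p)S'$. Since $S'$ is free over
$S$, it follows that $I^p=\sum s_ig_i^p$ with $s_i\in S$. Expand the $s_i$
over $S^p$ in the basis of monomials with all exponents less than $p$, and
take the coefficient of $1$. This gives $I^p=\sum t_i^pg_i^p$, so
$I=\sum t_ig_i$. The reduced functional then vanishes at $I$, a
contradiction.

So $I\in(g_1,\dots,g_k)S$ in characteristic zero. Applying the Reynolds
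operator, we write $I$ as a sum of products of invariants of smaller degree.
$\square$

\hd{7.3 Proof of Theorem 3}
For $d\ge3$, the algebra of invariants of $V_d$ has dimension $d-2$. The
first assertion therefore follows from Theorem 1 and Lemma 7.1. In the same
way, Theorem 2 gives $\beta(W)\le4d\dim W$.

By Weyl's polarization theorem \cite{Weyl}, it is enough to bound $\beta$
for modules that contain each $V_r$ at most $r+1$ times. Trivial summands
contribute only generators of degree one. Without them, such a module has
dimension at most $\sum_{r=1}^d(r+1)^2<(d+2)^3/3$. $\square$

\section{Discussion}

\hd{8.1 Small orders and even orders}
Some restriction on $d$ is necessary in Theorem 1(a). An invariant that does
not vanish at the quintic $x^5+x^2y^3$ has degree divisible by $6$, and the
quintic has no invariant of degree $6$. So $\sigma(V_5)\ge12$.

For large even $d$, Dixmier's conjecture predicts $\sigma(V_d)=d-1$, and our
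upper bound is twice this value. The loss occurs because we build invariants
mostly from quadratic covariants, whereas an invariant of degree $d-1$ has
odd degree. It would be natural to look for an analogue of Proposition 1 for
$F\star F\star F$.

\hd{8.2 The growth of the generators}
Since $\sigma\le\beta$, Theorems 1 and 3 give
$$d-1\le\beta(V_d)\le2(d-1)(d-2)\qquad(d\ge15).$$
The true order of growth of $\beta(V_d)$ remains open. The extra factor
$d-2$ comes only from Lemma 7.1, which uses nothing specific to $SL_2$.

\begin{stm}{Conjecture}
There is a constant $c$ such that $\beta(V_d)\le c\,d$ for all $d$.
\end{stm}

\end{document}
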